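\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\drift}{drift}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bary}{Bar}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\mathsf{g}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Local}{\textsf{Local}}
\newcommand{\Global}{\textsf{Global}}

\title{Chasing Convex Bodies in Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
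Friedman and Linial \cite{FL93} conjectured that convex sets can be chased competitively in every Euclidean space, and perhaps in all metric spaces. For $d$-dimensional normed spaces the optimal ratio is now known to be $\Theta(d)$. We take up the second half of their conjecture for Hadamard manifolds, the standard setting of geodesic convexity.

We give an $O(d)$-competitive algorithm for hyperbolic space, which is optimal. We obtain ratios polynomial in $d$ for the cone of positive definite matrices, for every irreducible symmetric space of nonpositive curvature, and under pinched negative curvature. In general, however, the conjecture fails even in a fixed dimension: we construct a six-dimensional Hadamard manifold of bounded curvature on which no algorithm is competitive, even for nested requests.
\end{abstract}

\section{Introduction}

In \emph{convex body chasing}, a player starts at a point $x_0$ of a geodesic metric space $X$ and is shown nonempty closed convex sets $K_1,K_2,\dots$ one at a time. Here a set is convex if it contains the geodesic between any two of its points. The player answers $K_t$ with a point $x_t\in K_t$, without knowing the later requests, and pays
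\[ \sum_{t\ge1}\dist(x_{t-1},x_t). \]
An algorithm is \emph{$C$-competitive} if it always pays at most $C\cdot\OPT$, where $\OPT$ is the least cost of serving the requests in hindsight. An instance is \emph{nested} if $K_1\supseteq K_2\supseteq\cdots$.

Friedman and Linial \cite{FL93} solved the problem in the plane and proved a lower bound of $\sqrt d$ in $\R^d$. They conjectured that competitive strategies exist ``in any Euclidean space and perhaps even in all metric spaces.'' The linear theory is now well developed. For nested instances, Bansal et al.\ \cite{BBE} gave a finite ratio, Argue et al.\ \cite{ABC} gave $O(d\log d)$ in every norm, and Bubeck et al.\ \cite{BKL} gave nearly optimal bounds in $\ell_p^d$. The Euclidean conjecture was proved in \cite{BLLS}. The ratio was then reduced to $O(d)$ \cite{AGGT,Sel}, in the second paper for every norm, and Christianson \cite{Chr} recently proved a matching lower bound in every norm.

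This paper asks whether the linear structure is needed. The $\sqrt d$ bound rules out infinite-dimensional Hilbert space, so the question concerns finite-dimensional spaces. The natural candidates are \emph{Hadamard manifolds}: complete, simply connected Riemannian manifolds of nonpositive sectional curvature. In these spaces geodesics are unique, the distance is convex, and projections onto convex sets are $1$-Lipschitz. To our knowledge, no competitive algorithm and no impossibility result was known for any curved Hadamard manifold. Our first theorem covers the main examples.

\begin{theorem}[Algorithms]\label{thm:upper}
Let $X$ be a Hadamard manifold of dimension $d$. Convex body chasing on $X$ has a deterministic algorithm with competitive ratio
\begin{itemize}
\item[(a)] $O(\kappa\,d^{5/4})$, if the sectional curvature lies in $[-\kappa^2,-1]$;
\item[(b)] $O(k^{5/2}d)$, if $X$ is a symmetric space of rank $k$ whose non-Euclidean irreducible factors are scaled to have least sectional curvature $-1$.
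\end{itemize}
\end{theorem}

The requests need not be nested or bounded, and the implied constants are absolute. Part (b) gives $O(n^{9/2})$ for positive definite $n\times n$ matrices with the affine-invariant metric. Rescaling the factors of a product preserves convexity, so every symmetric Hadamard manifold has a finite ratio. For real hyperbolic space the bound $O(d)$ is optimal: the instances of \cite{Chr} can be shrunk into a small ball of the Klein model, where convex sets are Euclidean convex sets and distances are nearly Euclidean.

One might now expect a bound for all Hadamard manifolds that depends only on the dimension. There is none.

\begin{theorem}[Impossibility]\label{thm:lower}
There is a six-dimensional Hadamard manifold with sectional curvature in $[-1,0]$ on which no online algorithm is competitive. This holds for nested compact requests with nonempty interior, for randomized algorithms against an oblivious adversary, and when an additive constant is allowed.
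\end{theorem}

On the way we show that the ratio is already unbounded over three-dimensional CAT(0) polyhedral complexes. We do not know the least dimension in which chasing fails, and we make no claim about running times.

\paragraph{Our Technique.}
The functional Steiner point of \cite{Sel} adds a random linear function to the work function, minimizes, and averages the minimizers. Its analysis relies on cancellation in a linear average. We use a different property of the random minimizer: its law \emph{spreads out} over time, in the convex order, up to a drift that can be charged to $\OPT$. In nonpositive curvature the player has to pay only for the drift. We apply this principle twice, with almost linear coordinates at small scales and with Busemann functions at large scales.

The $\sqrt d$ lower bound forces moves in $d$ orthogonal directions, which the optimum combines into one short diagonal. We show that negative curvature lets the adversary reuse directions. If a piece of space is attached to the rest along a segment, then from inside that piece all the outside directions transverse to the segment look like a single direction. This turns a lower bound of $L$ into one of nearly $\sqrt{1+L^2}$ without raising the dimension.

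\paragraph{The Greedy Algorithm.}
In $\R^d$, moving to the nearest feasible point is competitive on nested instances \cite{ABC}. This already fails in the hyperbolic plane. In the upper half-plane model, start at $(0,1)$ and request $\{(x,y):x\ge a\}$ for $a=\eps,2\eps,\dots,R$. As $\eps\to0$ the greedy path tends to a horocyclic arc of length $R$, while $\OPT=\operatorname{arcsinh}R$.

\subsection{Other Related Work}

The closest negative result is due to Papazov \cite{Pap}, who showed that the doubling and Assouad dimensions of a general metric space do not control the ratio for chasing metric balls. Ohta \cite{Oht} bounded the length of self-contracted curves, the continuous analogue of greedy paths, in Hadamard manifolds and some CAT(0) spaces. Negative curvature is known to increase the query complexity of geodesically convex optimization \cite{HM,Cri}. Our lower bound strings together many small copies of the previous level, as does the construction of Bubeck, Coester and Rabani \cite{BCR}, although the gain per level comes from a different source.

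\subsection{Reductions}

We reduce the problem of choosing points to that of choosing measures. Let $X$ be a Hadamard manifold. All measures below are compactly supported probability measures. Following \'Emery and Mokobodzki \cite{EM}, define the set of convex barycenters
\[ \Bary(\mu)=\Big\{x: g(x)\le\int g\,d\mu\ \text{ for all convex Lipschitz } g:X\to\R\Big\}. \]
It is closed and convex, and it is nonempty by Jensen's inequality for the usual barycenter \cite{Stu}. If $\mu$ is supported in a closed convex set $K$, then taking $g=\dist(\cdot,K)$ shows that $\Bary(\mu)\subseteq K$. Put
\[ \drift(\mu,\mu')=\sup\Big\{\int g\,d\mu-\int g\,d\mu' : g\text{ convex and $1$-Lipschitz}\Big\}. \]

\begin{claim}\label{cl:drift}
If $x\in\Bary(\mu)$, then $\dist(x,\Bary(\mu'))\le\drift(\mu,\mu')$.
\end{claim}

\begin{proof}
Let $\Delta=\drift(\mu,\mu')$. Closed balls are compact, so it suffices to take finitely many convex Lipschitz functions $g_1,\dots,g_m$ with $\int g_i\,d\mu'<0$ and to show that
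\[ \min\{\dist(x,y): g_i(y)\le0\text{ for all }i\}\le\Delta. \]
The set $\{(\dist(x,y),g_1(y),\dots,g_m(y)):y\in X\}+\R_+^{m+1}$ is convex, and any point of $\Bary(\mu')$ is strictly feasible. By Lagrange duality, the minimum equals
\[ \tilde g(x):=\inf_y\,[\dist(x,y)+g(y)] \]
for some nonnegative combination $g$ of the $g_i$. With $g$ fixed, the function $\tilde g$ is convex, $1$-Lipschitz, and at most $g$. Hence $\tilde g(x)\le\int\tilde g\,d\mu\le\Delta+\int g\,d\mu'\le\Delta$.
\end{proof}

\section{Preliminaries}

\subsection{Notation}

We write $[x,y]$ for a geodesic segment. For a closed convex set $C$, $\dist_C$ is the distance to $C$ and $\Pi_C$ is the nearest-point projection. For a Euclidean ball $B$, the averages over $B$ and over its boundary are $\E_B$ and $\E_{\partial B}$.

The \emph{work function} $W_t(x)$ is the least length of a path that starts at $x_0$, visits $K_1,\dots,K_t$ in order, and ends at $x$. It is $1$-Lipschitz and nondecreasing in $t$, and $W_0=\dist(x_0,\cdot)$. Its minimum is the optimal cost up to time $t$. It is convex, being a partial minimum of a jointly convex function. By backing up along the last leg of an optimal path, we see that
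\begin{equation}\label{eq:slope}
\text{if $x\notin K_t$, then $W_t$ decreases at unit rate in some direction at $x$.}
\end{equation}

\subsection{Geometry reminders}

Hadamard manifolds are CAT(0) spaces, and we use the following standard facts about complete CAT(0) spaces \cite{BH}. The distance is jointly convex, $\dist_C$ is convex, and $\dist(o,\cdot)^2$ is $2$-strongly convex. The map $\Pi_C$ is $1$-Lipschitz, and $\dist(x,p)^2\ge\dist_C(x)^2+\dist(\Pi_Cx,p)^2$ for $p\in C$. The derivative of $\dist(y,\cdot)$ at $x\ne y$ along a geodesic is minus the cosine of its angle with $[x,y]$. Closed, connected, locally convex sets are convex, and so are images of $1$-Lipschitz retractions. Gluing two such spaces along isometric closed convex subsets gives a CAT(0) space in which both are convex.

If $g$ is $\Lambda$-Lipschitz and $m$-strongly convex on a Riemannian manifold, with $m\ge0$, and $c$ is a $C^2$ curve, then in the weak sense
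\begin{equation}\label{eq:curve}
(g\circ c)''\ge m|\dot c|^2-\Lambda\,|\nabla_{\dot c}\dot c|.
\end{equation}
This follows by comparing $c$ with its tangent geodesics, and it needs only a $C^{1,1}$ metric.

\begin{theorem}[Hessian comparison; see \cite{Ebe,HI}]\label{thm:hess}
On a Hadamard manifold with curvature in $[-1,0]$, the Hessian of $\frac12\dist(o,\cdot)^2$ at distance $D$ from $o$ has eigenvalues between $1$ and $D\coth D\le1+D^2/3$. If the curvature is also at most $-1/\kappa^2$, then every Busemann function $b$ is $C^2$ and $1$-Lipschitz, with $\nabla^2b(v,v)\ge(1-Db(v)^2)/\kappa$ for unit vectors $v$.
\end{theorem}

\begin{theorem}[Greene and Wu \cite{GW}]\label{thm:GW}
A strongly convex function on a Riemannian manifold is a uniform limit of smooth convex functions.
\end{theorem}

Fix a smooth function $\chi:\R\to\R_+$ that is positive exactly on $(\frac13,\frac23)$ and has integral $\pi$. The next lemma is a variant of the warped product computation of Bishop and O'Neill \cite{BO}.

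\begin{lemma}\label{lem:warp}
Let $(M,\g)$ have curvature in $[-C,0]$, and let $f\ge0$ be smooth and convex on $M$ with $|\nabla f|,\|\nabla^2f\|\le C$. Give $M\times\R$ the metric $\g+(1+\chi(\tau)^2f^2)\,d\tau^2$. Then the curvature lies in $[-C',0]$, where $C'$ depends only on $C$, and the leaves $M\times\{\tau\}$ are totally geodesic. A smooth convex function $\psi$ on $M$ with $\langle\nabla\psi,\nabla f\rangle\ge0$ remains convex on $M\times\R$.
\end{lemma}

\begin{proof}
Let $F=(1+\chi^2f^2)^{1/2}$ and $n=F^{-1}\partial_\tau$, and differentiate $F$ along the leaves only. Koszul's formula shows that the leaves are totally geodesic, that $\nabla_vn=0$ for $v$ tangent to a leaf, and that $\nabla_nn=-\nabla F/F$. So the only new entry in the Hessian of $\psi$ is $\nabla^2\psi(n,n)=\langle\nabla\psi,\nabla F\rangle/F\ge0$.

Since $Fn$ is a Jacobi field along the geodesics of a leaf, the plane spanned by $n$ and a unit vector $v$ has curvature $-\nabla^2F(v,v)/F$. Here $0\le\nabla^2F(v,v)/F\le\chi\|\nabla^2f\|+\chi^2|\nabla f|^2$. The mixed curvature terms vanish by the Codazzi equation, so every sectional curvature is a convex combination of such a value and a sectional curvature of $M$.
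\end{proof}

The last lemma is the spreading property mentioned in the introduction. For linear $\Gamma$ it is the calculation behind the Steiner point algorithms \cite{BKL,Sel}.

\begin{lemma}\label{lem:spread}
Let $B\subset\R^k$ be a ball of radius $a$. Let $V\le V'$ be concave Lipschitz functions on a neighborhood of $B$, and put $U=V'-V$. Let $\Gamma$ be $\Lambda$-Lipschitz on an open convex set containing all their supergradients.
\begin{itemize}
\item[(i)] If $\Gamma$ is convex, then $\E_B\Gamma(\nabla V)-\E_B\Gamma(\nabla V')\le(k\Lambda/a)\,\E_{\partial B}U$.
\item[(ii)] If instead $\nabla^2\Gamma\succeq-I/r$ and $\nabla^2V,\nabla^2V'\succeq-rI$, the same bound holds with $k\,\E_BU$ added on the right.
\end{itemize}
\end{lemma}

\begin{proof}
By mollifying, we may assume that all three functions are smooth. Let $V_u=V+uU$ for $u\in[0,1]$, and let $n$ be the outer normal of $B$. The divergence theorem gives
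\[ \frac{d}{du}\E_B\Gamma(\nabla V_u)=\E_B[\nabla\Gamma(\nabla V_u)\cdot\nabla U]
=\frac ka\,\E_{\partial B}[U\,\nabla\Gamma\cdot n]+\E_B\big[U\tr\big(\nabla^2\Gamma\,(-\nabla^2V_u)\big)\big]. \]
The trace is nonnegative in case (i) and at least $-k$ in case (ii). Now use $U\ge0$ and integrate over $u$.
\end{proof}

\section{A Barycenter-Based Algorithm}

\subsection{Overview of the \Local{} and \Global{} Algorithms}

The algorithm uses two structures on $X$, with parameters $r,\sigma\in(0,1]$ and $k\ge1$.

An \emph{$r$-chart} at $z$ is a smooth map $\Psi:\{y\in\R^d:|y|\le r\}\to X$ with $\Psi(0)=z$ and $\frac12|v|\le|D\Psi(v)|\le2|v|$, which sends unit-speed lines to curves of acceleration at most $1/r$. By \eqref{eq:curve}, if $g$ is convex and $1$-Lipschitz on $X$, then
\begin{equation}\label{eq:semi}
g\circ\Psi\text{ is $2$-Lipschitz and }\nabla^2(g\circ\Psi)\succeq-I/r.
\end{equation}

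A \emph{$(k,\sigma)$-pencil} is a pair of $C^2$ maps $\ell:X\to\R$ and $h:X\to\R^k$ such that $\ell_\theta:=\ell+\theta\cdot h$ is convex and $\frac12$-Lipschitz whenever $|\theta|\le2$, and
\begin{equation}\label{eq:pencil}
\nabla^2\ell(v,v)+|Dh(v)|\ge\sigma\qquad\text{for all unit tangent vectors }v.
\end{equation}
Thus $h$ detects every direction in which $\ell$ is nearly flat. We normalize $\ell(x_0)=0$ and $h(x_0)=0$.

\begin{theorem}\label{thm:general}
If a $d$-dimensional Hadamard manifold has an $r$-chart at every point and a $(k,\sigma)$-pencil, then it has an $O(dk/(\sigma r))$-competitive algorithm.
\end{theorem}

As in \cite{BBE,ABC}, we first solve a bounded game. The procedure \Local{} plays near an anchor $z$, for as long as the requests can be served from $z$ at cost at most $s:=r/100$. The procedure \Global{} then moves the anchor.

\subsection{The Two Algorithms}

\hrule\smallskip
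\noindent\textbf{Algorithm} $\Local(z)$
\smallskip\hrule
\begin{enumerate}
\item Let $\Psi$ be an $r$-chart at $z$. Let $W_t$ be the work function, started at $z$, of the requests passed to this call.
\item On request $t$, let $y_{t,\theta}$ minimize $W_t(\Psi(y))+|y|^2/r+\theta\cdot y$ over $|y|\le r$.
\item Let $\mu_t$ be the law of $\Psi(y_{t,\theta})$, for $\theta$ uniform in $\{\theta\in\R^d:|\theta|\le\frac1{20}\}$. Move to the nearest point of $\Bary(\mu_t)$.
\end{enumerate}
\hrule\smallskip
\noindent\textbf{Algorithm} $\Global$
\smallskip\hrule
\begin{enumerate}
\item Set $z\gets x_0$. Let $W_t$ be the work function of the whole instance.
\item Start a phase. Pass the requests to a new call of $\Local(z)$, stopping at the first request $K_t$ that raises the optimal cost of the phase, started from $z$, above $s$. This request is the last one of the phase and is not passed on.
\item Let $x_{t,\theta}$ be a minimizer of $W_t+\ell_\theta$, chosen measurably. Let $\mu_t$ be its law, for $\theta$ uniform in the unit ball of $\R^k$.
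\item Set $z\gets\Pi_{\Bary(\mu_t)}z$, serve $K_t$ by moving to $z$, and return to Step 2.
\end{enumerate}
\hrule

\subsection{Cost Analysis}

\begin{lemma}\label{lem:local}
If the requests passed to $\Local(z)$ have optimal cost $m\le r/100$ from $z$, then the procedure serves them at cost at most $82\,dm$.
\end{lemma}

\begin{proof}
Let $V_t(\theta)$ be the minimum value in Step 2, and let $B$ be the ball in Step 3. By \eqref{eq:semi}, the objective is $(1/r)$-strongly convex. Hence $V_t$ is concave, $\nabla V_t(\theta)=y_{t,\theta}$, and $\nabla^2V_t\succeq-rI$. Also $V_t$ is nondecreasing in $t$.

Let $\theta\in B$. Since $W_0(\Psi(y))\ge|y|/2-o(|y|)$, we have $y_{0,\theta}=0$, $V_0(\theta)=0$ and $\mu_0=\delta_z$. A minimizer of $W_t$ lies within distance $m$ of $z$. Lifting the geodesic to it, we can write it as $\Psi(y)$ with $|y|\le2m$. Therefore
\[ V_t(\theta)\le m+4m^2/r+m/10\le1.14\,m. \]
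As $W_t\ge0$, the number $u=|y_{t,\theta}|/r$ satisfies $u^2-u/20\le0.0114$, so $u\le0.15$. Thus $y_{t,\theta}$ is an interior minimizer, and $|2y_{t,\theta}/r+\theta|\le0.35$. It follows that $W_t$ decreases at rate at most $0.7$ in every direction at $\Psi(y_{t,\theta})$. By \eqref{eq:slope}, $\mu_t$ is supported in $K_t$, so the request is served.

Finally, apply Lemma~\ref{lem:spread}(ii) to $\Gamma=g\circ\Psi$, using \eqref{eq:semi}. This gives
\[ \drift(\mu_{t-1},\mu_t)\le40d\,\E_{\partial B}(V_t-V_{t-1})+d\,\E_B(V_t-V_{t-1}). \]
The right side telescopes to at most $41d\cdot2m$, and Claim~\ref{cl:drift} finishes the proof.
\end{proof}

From now on $W_t$, $x_{t,\theta}$ and $\mu_t$ refer to \Global, and $B$ is the unit ball of $\R^k$. Since $\ell_\theta$ is $\frac12$-Lipschitz, the minimizers exist and are bounded, $\mu_0=\delta_{x_0}$, and \eqref{eq:slope} gives $x_{t,\theta}\in K_t$. So Step 4 serves $K_t$. Define
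\[ V_t(\theta)=\min(W_t+\ell_\theta),\qquad \Phi_t=(k+1)\,\E_BV_t+k\,\E_{\partial B}V_t,\qquad \eps=\sigma s/6. \]
For $|\theta|\le2$, the function $V_t$ is concave in $\theta$ and nondecreasing in $t$, with $0=V_0\le V_t\le\frac32\OPT$. Moreover $\nabla V_t(\theta)=h(x_{t,\theta})$ for almost every $\theta$. In particular, $\Phi_t$ increases from $0$ to at most $O(k)\,\OPT$.

The next lemma says that a minimizer is stable once its image under $h$ is held fixed.

\begin{lemma}\label{lem:growth}
Let $y=x_{t,\theta}$ with $\theta\in B$. Then for all $x\in X$,
\[ (W_t+\ell)(x)+2|h(x)-h(y)|-(W_t+\ell)(y)\ \ge\ \eps\,\big(\dist(x,y)-s/4\big). \]
\end{lemma}

\begin{proof}
Let $D=\dist(x,y)$, and suppose first that $D\le1$. Restrict $\ell$ and $h$ to the unit-speed geodesic from $y$ to $x$. The convexity of the whole pencil gives $|h''|\le\ell''/2$, and hence $\ell_\theta''\ge\ell''/2$. Put
\[ A=\int_0^D(D-u)\,\ell''(u)\,du,\qquad S=A/2+|h(x)-h(y)|. \]
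Since $W_t$ is convex and $y$ is a minimizer, $W_t+\ell_\theta$ is larger at $x$ than at $y$ by at least $A/2$. So the left side in the lemma is at least $S$.

Taylor's formula gives $D|h'(0)|\le S$. By \eqref{eq:pencil}, we have $\sigma\le\ell''(u)+|h'(0)|+\frac12\int_0^u\ell''$. Multiplying by $D-u$ and integrating,
\[ \sigma D^2/2\le A+S/2+A/4\le3S. \]
Thus the left side is at least $\sigma D^2/6$ for $D\le1$. It is convex in $x$, because
\begin{equation}\label{eq:joint}
\ell(x)+2|h(x)-c|=\max_{|\xi|\le2}\,[\ell_\xi(x)-\xi\cdot c],
\end{equation}
and it vanishes at $y$. So it is at least $\sigma D/6$ for $D\ge1$. To conclude, note that $\min(D,D^2)\ge s(D-s/4)$.
\end{proof}

\begin{lemma}\label{lem:phase}
Suppose a completed phase consists of the requests $t+1,\dots,t'$. Then
\[ \drift(\mu_t,\mu_{t'})\le\frac s4+\frac{\Phi_{t'}-\Phi_t}{\eps}
\qquad\text{and}\qquad s\le\frac{2(\Phi_{t'}-\Phi_t)}{\eps}. \]
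\end{lemma}

\begin{proof}
Let $U=V_{t'}-V_t$. Given a convex $1$-Lipschitz function $g$, define on $\R^k$
\[ \Gamma(c)=\min_{x\in X}\big[(W_t+\ell)(x)+2|h(x)-c|+\eps g(x)\big]. \]
It is finite and $2$-Lipschitz, and it is convex by \eqref{eq:joint}. Lemma~\ref{lem:growth} and the inequality $W_t\le W_{t'}$ give, for almost every $\theta\in B$,
\begin{align*}
\Gamma(\nabla V_t(\theta))&\ge(W_t+\ell+\eps g)(x_{t,\theta})-\eps s/4,\\
\Gamma(\nabla V_{t'}(\theta))&\le(W_{t'}+\ell+\eps g)(x_{t',\theta}).
\end{align*}
By the divergence theorem,
\[ \E_B\,(W_t+\ell)(x_{t,\theta})=\E_B[V_t-\theta\cdot\nabla V_t]=(k+1)\,\E_BV_t-k\,\E_{\partial B}V_t, \]
and likewise at time $t'$. Lemma~\ref{lem:spread}(i) now yields
\[ \eps\Big(\int g\,d\mu_t-\int g\,d\mu_{t'}-\frac s4\Big)\le(k+1)\,\E_BU-k\,\E_{\partial B}U+2k\,\E_{\partial B}U=\Phi_{t'}-\Phi_t. \]
This proves the first bound.

For the second, let $f(x)$ be the optimal cost of serving the phase from $x$. It is convex and $1$-Lipschitz. The anchor $z\in\Bary(\mu_t)$ of the phase has $f(z)>s$, so $\int f\,d\mu_t>s$. On the other hand, $W_{t'}(x_{t',\theta})=W_t(y)+L$ for some point $y$ and some path of length $L$ from $y$ to $x_{t',\theta}$ that serves the phase. As $\ell_\theta$ is $\frac12$-Lipschitz, $U(\theta)\ge L/2$. Hence $f(x_{t',\theta})\le2L\le4U(\theta)$, and
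\[ s<4\,\E_BU+\drift(\mu_t,\mu_{t'})\le s/4+(2+1/\eps)(\Phi_{t'}-\Phi_t). \]
The bound follows because $\eps\le1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
In a completed phase, \Local{} pays at most $82ds$. By the triangle inequality and Claim~\ref{cl:drift}, the move to the new anchor costs at most $82ds+\drift(\mu_t,\mu_{t'})$. By Lemma~\ref{lem:phase}, the phase therefore costs $O(d/\eps)(\Phi_{t'}-\Phi_t)$. These bounds sum to $O(dk/\eps)\,\OPT$.

An unfinished last phase costs at most $82d\cdot\OPT$ if it is also the first phase. Otherwise it costs at most $82ds$, which we charge to the preceding phase.
\end{proof}

\subsection{Charts and Pencils}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(a)]
Rescale so that the curvature lies in $[-1,-1/\kappa^2]$. If $b$ is a Busemann function, Theorem~\ref{thm:hess} shows that $\ell=b/4$ and $h=b/8$ form a $(1,\frac1{8\kappa})$-pencil.

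For charts we use almost linear coordinates, in the manner of Jost and Karcher \cite{JK}. Let $a=d^{-1/4}/4$, let $e_1,\dots,e_d$ be an orthonormal basis at $z$, and set
\[ F_i(x)=\frac{\dist(x,z)^2-\dist(x,\exp_z(ae_i))^2+a^2}{2a}. \]
Then $F(z)=0$, and $DF$ is an isometry at $z$. Within distance $a$ of $z$, Theorem~\ref{thm:hess} gives $\|\nabla^2F_i\|\le4a/3$. So $|\nabla^2F(v,w)|\le\frac43a\sqrt d=\frac1{12a}$ for unit vectors $v,w$, and the singular values of $DF$ on this ball lie in $[\frac{11}{12},\frac{13}{12}]$. Lifting radial segments gives a smooth right inverse $\Psi$ of $F$ on the Euclidean ball of radius $r=a/2$. It sends unit-speed lines to curves of acceleration at most $(\frac{12}{11})^3\frac1{12a}\le1/r$. Thus $\Psi$ is an $r$-chart, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(b)]
Here $\exp_z$ is an $r$-chart for an absolute constant $r$. Indeed, the curvature tensor $R$ is parallel and has operator norm $O(1)$. For $|y|\le1$ and $|v|=1$, consider $c(t,u)=\exp_z(t(y+uv))$ at $u=0$, for $t\in[0,1]$. The Jacobi field $J=\partial_uc$ satisfies $|J|,|J'|=O(1)$ and $1\le|J(1)|\le\sinh1$. Differentiating the Jacobi equation in $u$ shows that $N=\nabla_uJ$ solves the Jacobi equation with zero initial data and a forcing term of size $O(|c'||J||J'|)$. So the acceleration $N(1)$ has norm $O(1)$.

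For the pencil we use Iwasawa coordinates \cite{Ebe}. They provide a Riemannian submersion $P:X\to\R^k$ for which the metric takes the form $|dP|^2+\sum_\alpha e^{2\alpha\cdot P}\g_\alpha$. The sum is over the positive restricted roots $\alpha\in\R^k$, and the $\g_\alpha$ are fixed nonnegative quadratic forms on the fiber. Consequently, with $v=v_0+\sum v_\alpha$ the corresponding orthogonal decomposition,
\[ |DP(v)|=|v_0|,\qquad\nabla^2(\xi\cdot P)(v,v)=\sum_\alpha(\alpha\cdot\xi)\,|v_\alpha|^2\qquad(\xi\in\R^k). \]
Our scaling means that the longest root of each factor has length $1$. Let $w$ be the vector in the span of the roots with $\alpha\cdot w=1$ for all simple roots. In each classical root system its standard coordinates are $O(k)$, and there are finitely many exceptional systems, so $|w|=O(k^{3/2})$.

Put $\sigma=1/(4|w|+4)$, $\ell=2\sigma\,w\cdot P$ and $h=\sigma P$. For $|\theta|\le2$ we have $\alpha\cdot(2w+\theta)\ge0$ and $\sigma|2w+\theta|\le\frac12$. For unit $v$ we have $\nabla^2\ell(v,v)+|Dh(v)|\ge2\sigma(1-|v_0|^2)+\sigma|v_0|\ge\sigma$. So this is a $(k,\sigma)$-pencil, and Theorem~\ref{thm:general} applies.
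\end{proof}

\section{A Manifold Where Chasing Fails}

We first isolate a configuration of convex sets that produces hard instances, and we build it in three-dimensional polyhedral spaces. Smoothing it takes two more dimensions. The sixth dimension holds the adversary's random choices.

\subsection{Ladders}\label{sec:ladders}

Call two closed convex sets $Q,K$ in a CAT(0) space \emph{compatible} if $\Pi_K(Q)\subseteq Q$ and $\Pi_Q(K)\subseteq K$.

\begin{lemma}\label{lem:compat}
If some $1$-Lipschitz retraction $R$ onto $K$ maps $Q$ into $Q$, then $Q$ and $K$ are compatible.
\end{lemma}

\begin{proof}
Let $x\in K$ and $y=\Pi_Qx$. Then $R(y)\in Q$ is at least as close to $x$ as $y$ is, so $y=R(y)\in K$. For the other inclusion, exchange the two sets and use the retraction $\Pi_Q$.
\end{proof}

A \emph{ladder} from $p$ to $q\neq p$ is a sequence of pairs $(Q_t,K_t)$ of compact convex sets, $t=1,\dots,n$, such that $p\in Q_t$ for all $t$, $K_1\supseteq\dots\supseteq K_n\ni q$, and $K_t$ is compatible with $Q_s$ whenever $t<s$. Its \emph{value} is
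\[ \sum_t\dist(Q_t,K_t)\big/\dist(p,q). \]

\begin{lemma}\label{lem:game}
If $Y$ contains a ladder of value $L$, then nested chasing has ratio at least $L$ in a CAT(0) space obtained by gluing $2^n$ copies of $Y$.
\end{lemma}

\begin{proof}
Halve the interval $\{1,\dots,2^n\}$ repeatedly, and let $t(j)\in\{1,\dots,n\}$ be the step that separates $j$ from $j+1$. Glue copy $j$ to copy $j+1$ along $Q_{t(j)}$. At step $t$ the adversary keeps a random half $J$ of the current interval, and requests the union of the copies of $K_t$ indexed by $J$.

The gluing sets inside $J$ are sets $Q_s$ with $s>t$. So applying $\Pi_{K_t}$ in each of these copies is a well-defined $1$-Lipschitz retraction, and the request is convex. Any path between the two possible requests at step $t$ passes through $Q_t$. Folding all the copies onto $Y$ shows that its length is at least $2\dist(Q_t,K_t)$. The player therefore pays at least $\dist(Q_t,K_t)$ in expectation at step $t$. All copies share the starting point $p$, so $\OPT\le\dist(p,q)$.
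\end{proof}

\subsection{Long Ladders in Dimension Three}

A \emph{tree of polytopes} has a convex polytope of dimension at most $3$ at each vertex of a finite tree, with adjacent polytopes glued isometrically along a convex polytope contained in both. It is a CAT(0) space.

\begin{theorem}\label{thm:ladder}
Trees of polytopes contain ladders of arbitrarily large value.
\end{theorem}

The sets $Q_t$ below are finite unions of polytopes. So Lemma~\ref{lem:game} gives three-dimensional CAT(0) polyhedral complexes with arbitrarily large ratio.

\begin{proof}
We strengthen the statement for the induction. For $c>0$, call a ladder in a tree of polytopes \emph{$c$-upright} if $[p,q]$ lies in a single polytope and, for every $t$:
\begin{itemize}
\item $Q_t\cap[p,q]=[p,x_t]$ for some $x_t\ne q$;
\item for each $y\in Q_t$, the derivative of $\dist(y,\cdot)$ at $x_t$ in the direction of $q$ is at least $-c$.
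\end{itemize}
Call $L$ \emph{attainable} if for every $c>0$ there is a $c$-upright ladder of value at least $L$. The empty ladder on a segment shows that $0$ is attainable. We prove that if $L$ is attainable, then so is every $L'<\sqrt{1+L^2}$. This implies the theorem.

Fix $c>0$. Choose $\beta\in(0,\pi/2)$, then small $\eps,h\in(0,1)$, and then a large integer $N$, so that
\begin{equation}\label{eq:params}
\frac{(1-\eps)\big(\sin\beta+(1-\eps)L\cos\beta\big)}{\sqrt{1+h^2}}\ge L',
\qquad h+\frac1{N\eps h}\le c.
\end{equation}

\paragraph{The space.}
Seen from above, the space is a saw with $N$ teeth. Seen from the side, it is a thin wedge. In $\R^3$, with the third coordinate vertical, let
\[ a_i=(i/N,\,0,\,0),\qquad b_i=(i/N,\,0,\,-h(1-i/N)),\qquad p=b_0,\qquad q=a_N=b_N. \]
For $0\le i<N$, let
\[ z_i=a_i+\tfrac{\sin\beta}N(\sin\beta,\cos\beta,0),\qquad
\Delta_i=\conv(a_i,z_i,a_{i+1}),\qquad T_i=\conv(\Delta_i,b_i,b_{i+1}). \]
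The horizontal triangle $\Delta_i$ has a right angle at $z_i$. Its legs $[a_i,z_i]$ and $[z_i,a_{i+1}]$ have lengths $\sin\beta/N$ and $\cos\beta/N$. Glue each tooth $T_i$ to the vertical triangle $\conv(p,a_0,q)$ along their intersection.

Let $p_i\in[z_i,a_{i+1}]$ be at distance $\eps\cos\beta/N$ from $z_i$, and let $c'=\eps\cos\beta/(2N)$. Take a space with a $c'$-upright ladder of value at least $L$ and with $n$ pairs. Glue a scaled copy $Y_i$ of it to $T_i$, identifying the segment between its two endpoints with $[p_i,a_{i+1}]$, in this orientation. Write $(Q^i_t,K^i_t)$ for the ladder in $Y_i$, and $x^i_t$ for its points $x_t$.

The result $Y$ is a tree of polytopes. It is also a chain of the spaces $U_i=T_i\cup Y_i$, in which $U_{i-1}$ is glued to $U_i$ along the vertical segment $[a_i,b_i]$. Define
\[ P_i=[a_i,b_i]\cup\bigcup_{j<i}U_j,\qquad F_i=\bigcup_{j>i}(\Delta_j\cup Y_j),\qquad S^i_t=\conv(a_i,b_i,z_i,x^i_t)\subseteq T_i. \]
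The new ladder consists of the following pairs, for $0\le i\le(1-\eps)N$ and $0\le t\le n$, in lexicographic order:
\begin{align*}
Q_{i,0}&=P_i, & K_{i,0}&=[z_i,a_{i+1}]\cup Y_i\cup F_i,\\
Q_{i,t}&=P_i\cup S^i_t\cup Q^i_t, & K_{i,t}&=K^i_t\cup F_i\qquad(t\ge1).
\end{align*}
The sets $Q_{i,t}$ contain $p$. The sets $K_{i,t}$ are nested and contain $q$.

\paragraph{Convexity of $Q_{i,t}$.}
The set $P_i$ is convex and contains the whole gluing segment $[a_i,b_i]$, as does $S^i_t$. So it suffices to show that $S^i_t\cup Q^i_t$ is convex in $U_i$.

Let $e$ be the unit vector from $z_i$ toward $a_{i+1}$. For $y\in\{a_i,b_i,z_i\}$ we have
\[ (x^i_t-y)\cdot e=|x^i_t-z_i|\ge2c'\ge c'\,|x^i_t-y|. \]
The inequality between the outer terms then holds for all $y\in S^i_t$, by convexity. Now let $y\in S^i_t$ and $y'\in Q^i_t$. The geodesic between them passes through any point that minimizes the convex function $\dist(y,\cdot)+\dist(\cdot,y')$ on $[p_i,a_{i+1}]$. The forward derivative of this function at $x^i_t$ is at least $c'-c'=0$. So there is a minimizer in $[p_i,x^i_t]\subseteq S^i_t\cap Q^i_t$, and the geodesic stays in $S^i_t\cup Q^i_t$.

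\paragraph{Convexity of $K_{i,t}$ and compatibility.}
For $x\in\{z_i,p_i\}$ define a map $R_x$ on $Y$ as follows. It sends $P_i$ to $x$ and projects $T_i$ onto $[x,a_{i+1}]$. It projects each later tooth $T_j$ vertically onto $\Delta_j$, and it fixes $Y_j$ for $j\ge i$. These rules agree on all gluing sets, so $R_x$ is $1$-Lipschitz.

The map $R_{z_i}$ is a retraction onto $K_{i,0}$. It sends $Q_{i,s}$ into $[z_i,x^i_s]\cup Q^i_s\subseteq Q_{i,s}$ for $s\ge1$. The map $R_{p_i}$ is a retraction onto $Y_i\cup F_i$, in which $F_i$ is attached at the single point $a_{i+1}\in K^i_t$. It sends $Q_{i,s}$ into $Q^i_s$. For $t\ge1$, follow $R_{p_i}$ by $\Pi_{K^i_t}$ on $Y_i$ and by the identity on $F_i$. This is a $1$-Lipschitz retraction onto $K_{i,t}$, and by compatibility in $Y_i$ it sends $Q_{i,s}$ into $Q^i_s$ for $s>t$.

The retraction onto $K_{i,t}$, for any $t\ge0$, also preserves $Q_{j,s}$ for $j>i$. Indeed, it maps $P_j$ into $P_j$, flattens $S^j_s$ onto its top face, and fixes $Q^j_s$. So each $K_{i,t}$ is convex, and Lemma~\ref{lem:compat} shows that we have a ladder.

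\paragraph{Uprightness.}
We have $Q_{i,t}\cap[p,q]=[p,b_i]$, and $[p,q]$ leaves $b_i$ inside $T_i$ in the direction $(1,0,h)/\sqrt{1+h^2}$. Let $y\in Q_{i,t}$.

If $y\in P_i$, every path from $y$ into $T_i$ meets $[a_i,b_i]$. Moving a distance $u$ from $b_i$ toward $q$ changes the height by at most $hu$, so it reduces the distance to any point of $[a_i,b_i]$ by at most $hu$. The derivative is thus at least $-h$.

Otherwise, the geodesic from $b_i$ to $y$ starts inside $S^i_t$. The other three vertices of $S^i_t$ are at height at least $\eps h$ above $b_i$, and at horizontal distance at most $1/N$ from it. So the initial unit direction has horizontal part at most $1/(N\eps h)$. By \eqref{eq:params}, the cosine of its angle with $[b_i,q]$ is at most $c$.

\paragraph{The value.}
A path from $Q_{i,0}$ to $K_{i,0}$ must cross $T_i$ from $[a_i,b_i]$ to $[z_i,a_{i+1}]\cup[a_{i+1},b_{i+1}]$. Its length is therefore at least $\sin\beta/N$. For $t\ge1$, the retraction $R_{p_i}$ shows that $\dist(Q_{i,t},K_{i,t})\ge\dist(Q^i_t,K^i_t)$, and these distances sum to at least $L(1-\eps)\cos\beta/N$. There are at least $(1-\eps)N$ indices $i$, and $\dist(p,q)=\sqrt{1+h^2}$. By \eqref{eq:params}, the value is at least $L'$.
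\end{proof}

\subsection{Smoothing}

Approximating the distances of $Y$ by those of a manifold is not enough, because convex hulls in the manifold might be much larger than in $Y$. We build an approximation in which the convex sets survive.

Let $Y$ be a tree of polytopes over the tree $\cT$. We may assume that $\cT$ has degree at most $3$, by replacing a polytope with a path of copies of itself glued along the whole polytope. Place each polytope in its own copy of $\R^3$, called a \emph{flat}. Since $\cT$ is a tree, we can choose coordinates so that the gluing along each edge $e$ is the identity on a polytope $A_e\subset\R^3$. Gluing the flats along the sets $A_e$ gives a CAT(0) space $Z$. It contains $Y$ as a convex subset, since projecting each flat onto its polytope is a $1$-Lipschitz retraction.

Draw the infinite $3$-regular tree with unit edges in the plane, and attach a Euclidean half-plane along the boundary line of each complementary region. Each edge $e$ is now the core of a flat strip $[0,1]\times\R$, with coordinates $(\tau_e,\rho)$, and each vertex is a cone point of angle $3\pi$. Replace the disc of radius $1/4$ at each vertex by a fixed smooth, rotationally symmetric cap of nonpositive curvature. This gives a Hadamard surface $(\Sigma,\g_\Sigma)$ of bounded curvature.

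Regard $\cT$ as a subtree of the infinite tree. On $\R^3\times\Sigma$ define
\begin{equation}\label{eq:metric}
\g_\eps=|dy|^2+\eps^2\g_\Sigma+\sum_{e\in\cT}\chi(\tau_e)^2f_{e,\eps}(y)^2\,d\tau_e^2 .
\end{equation}
Here $f_{e,\eps}\ge\dist_{A_e}$ is the convolution of $\dist_{A_e}$ with a symmetric mollifier of radius $\eps$, and $f_{e,0}=\dist_{A_e}$. After the substitution $y=\eps y'$, the metric $\eps^{-2}\g_\eps$ is locally either the product metric or a metric as in Lemma~\ref{lem:warp}, with absolute constants. It dominates the product metric, so it is complete. Thus it is a Hadamard metric whose curvature is bounded by an absolute constant.

Let $\Sigma_\cT\subset\Sigma$ be the compact region with $|\rho|\le1$ that lies over the $\frac13$-neighborhood of $\cT$, caps included. Put $\Omega=\R^3\times\Sigma_\cT$. Its faces are totally geodesic and meet at right angles, so $\Omega$ is convex for every $\eps>0$.

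We have $\g_\eps\ge\g_0$ and $\g_\eps\to\g_0$ locally uniformly. Hence the distances on $\Omega$ converge to the length pseudometric of $\g_0$, and by equicontinuity they converge uniformly on compact sets. Identifying points at distance zero gives a proper length space $\Omega_0$. It is CAT(0), as a limit of CAT(0) spaces.

\begin{lemma}\label{lem:embed}
The sets $\R^3\times\{v\}$, for $v$ a vertex of $\cT$, form an isometric convex copy of $Z$ in $\Omega_0$.
\end{lemma}

\begin{proof}
The natural map $Z\to\Omega_0$ is $1$-Lipschitz, so it suffices to give a $1$-Lipschitz left inverse. Over an edge $e=vv'$ of $\cT$, put $\phi=\int_0^{\tau_e}\chi\in[0,\pi]$ and $a=\Pi_{A_e}y$. Send $(y,\tau_e,\rho)$ to
\[ a+|\cos\phi|\,(y-a), \]
in the flat of $v$ if $\phi\le\pi/2$ and in the flat of $v'$ otherwise. Elsewhere send a point to $y$ in the flat of the nearest vertex.

Let $u=|y-a|$. Along a path, the image velocity in the direction of $y-a$ has size $|\dot u\cos\phi-u\dot\phi\sin\phi|\le(\dot u^2+u^2\dot\phi^2)^{1/2}$. The part of $\dot y$ orthogonal to $y-a$ stays orthogonal and does not grow. Since $\g_0=|dy|^2+u^2d\phi^2$, lengths do not increase.
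\end{proof}

\begin{lemma}\label{lem:lift}
Let $C\subseteq Z$ be compact and convex, and let $0<\eta<1$. For all small $\eps$ there is a compact $\g_\eps$-convex subset of $\Omega$ that contains the preimage of $C$, and whose image in $\Omega_0$ lies within distance $\eta$ of $C$.
\end{lemma}

\begin{proof}
We regard functions on $\Omega_0$ as functions on $\Omega$. Fix $o\in C$, let $\gamma=\eta/(2(\diam C+2)^2)$, and define on $\Omega_0$
\[ u=\dist_C+\gamma\dist(o,\cdot)^2,\qquad g=u+5\dist_Z,\qquad D=\{\dist_C\le1\}. \]
Both functions are $2\gamma$-strongly convex, and $u$ is $2$-Lipschitz on $\{\dist_C\le2\}$. We modify $g$ near $Z$ by taking maxima, in the style of Richberg \cite{Ric}, to make it $\g_\eps$-convex.

\emph{Away from $Z$.} A point outside $Z$ has $\tau_e\in(\frac13,\frac23)$ and $y\notin A_e$ for some $e$. Near it, $\Omega_0$ carries the nondegenerate $C^{1,1}$ metric $|dy|^2+\chi^2\dist_{A_e}^2d\tau_e^2$. Apart from the flat factor $\eps^2d\rho^2$, on which $g$ does not depend, $\g_\eps$ converges to this metric locally in $C^1$. So the Christoffel symbols converge. By \eqref{eq:curve}, $g$ is locally $\g_\eps$-convex near any given compact set disjoint from $Z$, once $\eps$ is small.

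\emph{Near a point $x\in Z\cap D$.} Let $y$ be the $\R^3$-coordinate of $x$. Repeat the whole construction with each $A_e$ that contains $y$ replaced by its tangent cone at $y$. Since the $A_e$ are polytopes, this does not change $\g_\eps$ over a fixed neighborhood of $y$, for small $\eps\ge0$. In the modified space, the flats containing $x$ form a convex Euclidean cone with apex $x$, which agrees with $Z$ near $x$. For points of the cone write $|v|=\dist(x,v)$ and $\langle v,w\rangle=|v||w|\cos\angle(v,w)$.

The directional derivative $u'$ of $u$ at $x$ is convex and positively homogeneous on the cone. If $u'\ge0$, put $\sigma=0$ and let $w$ be any unit vector. Otherwise let $-\sigma\ge-2$ be the minimum of $u'$ on unit vectors, attained at $w$. In both cases
\[ u'(v)\ge-\sigma\langle w,v\rangle. \]
To see this when $\sigma>0$, let $v_t$ be the geodesic from $w$ to $v$, and differentiate $-\sigma|v_t|\le u'(v_t)\le-(1-t)\sigma+t\,u'(v)$ at $t=0$.

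Let $b=\lim_{R\to\infty}(\dist(\cdot,Rw)-R)$ in the modified $\Omega_0$, and put $\ell_x=u(x)+\sigma b$. On the cone $b(v)=-\langle w,v\rangle$. So strong convexity gives $\ell_x\le u-\gamma\dist(x,\cdot)^2$ on $Z$ near $x$. For $x'\in\Omega_0$ near $x$, we compare with $\Pi_Zx'$ and use that $\ell_x$ and $u$ are $2$-Lipschitz:
\[ \ell_x(x')\le g(x')-\dist_Z(x')-\gamma\dist(x,\Pi_Zx')^2 . \]
Thus on a small closed ball $B_x$ we have $\ell_x<g$, except for equality at $x$. Moreover, $\ell_x$ is a uniform limit on $B_x$ of locally $\g_\eps$-convex functions $\ell_{x,\eps}$. These are obtained by replacing $b$ with $\dist(\cdot,Rw)-R$, measured in the modified metric $\g_\eps$, and letting $R\to\infty$ slowly as $\eps\to0$.

\emph{Patching.} Choose $\delta_x\in(0,\gamma)$ with $\ell_x+\delta_x<g$ on $\partial B_x$. The open sets $\{\ell_x+\delta_x/2>g\}\cap B_x$ cover $Z\cap D$. Take a finite subcover. On the preimage of $D$, let $G_\eps$ be the maximum of $g$ and of those chosen functions $\ell_{x,\eps}+\delta_x$ whose ball contains the point.

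For small $\eps$, each of these functions is strictly below $g$ near the boundary of its ball. In turn, $g$ is strictly below the maximum on the sets of the subcover, and the rest of $D$ is compact and disjoint from $Z$. Hence $G_\eps$ is continuous and locally $\g_\eps$-convex, with $g\le G_\eps\le g+2\gamma$. The set $\{G_\eps\le\eta\}$ is compact and locally convex, and it lies within $\eta$ of $C$. It contains the preimage of $C$, which is connected. The component containing this preimage is the required set.
\end{proof}

\begin{lemma}\label{lem:five}
There is a five-dimensional Hadamard manifold $M$ of bounded curvature with the following property. For every integer $L\ge1$ there are an integer $n\ge1$, a scale $\lambda\ge\max(2^n,10n^3)$, points $p,q$, and compact convex sets $Q_t\ni p$ and $K_t\ni q$ for $1\le t\le n$, such that each $Q_t$ is a domain with smooth boundary and, with $\alpha=1/n$,
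\begin{gather*}
\dist(p,q)<2\lambda,\qquad\sum_t\dist(Q_t,K_t)>L\lambda,\\
\dist(\Pi_{Q_s}x,K_t)<\alpha^3\lambda/2\quad\text{for all $t<s$ and $x\in K_t$}.
\end{gather*}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:ladder}, take a ladder of value greater than $L$ with $\dist(p,q)=1$. Apply Lemma~\ref{lem:lift} to its sets, letting $\eta\to0$ slowly as $\eps\to0$. The distances between the sets converge. The nearest-point projections converge uniformly as well, since a limit of nearest points is a nearest point, and nearest points in $\Omega_0$ are unique. By compatibility, the three inequalities hold in $(\Omega,\eps^{-2}\g_\eps)$ with $\lambda=1/\eps$, for small $\eps$.

Place the trees for $L=1,2,\dots$ disjointly in the $3$-regular tree. Let $M=\R^3\times\Sigma$, with the product metric plus the rescaled edge terms of \eqref{eq:metric} for all these trees. It is a Hadamard manifold of bounded curvature, and it contains each rescaled $\Omega$ as a convex subset.

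Finally, apply Theorem~\ref{thm:GW} to $\dist_{Q_t}$ plus a small multiple of $\dist(p,\cdot)^2$. A regular sublevel set is a smooth convex domain that contains $Q_t$ and is arbitrarily close to it. The inequalities are strict, so they survive when $Q_t$ is replaced by such a domain.
\end{proof}

\subsection{The Adversary}

We now carry out the gluing of Lemma~\ref{lem:game} smoothly, along one more coordinate.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $L$ and the data of Lemma~\ref{lem:five}. Fix a smooth convex function $\xi:\R\to\R_+$ with $\xi(u)=0$ for $u\le0$ and $\xi(u)=u-1$ for $u\ge2$. Put
\[ f_s=\xi(\dist_{Q_s}-\alpha\lambda). \]
This function is smooth and convex, it vanishes at $p$, and $f_s\ge\dist_{Q_s}-2\alpha\lambda$. Its gradient and Hessian are bounded independently of $L$. Indeed, $\dist_{Q_s}$ is touched from above by the distance to the nearest point of $Q_s$, to which Theorem~\ref{thm:hess} applies after rescaling.

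With $t(j)$ as in Lemma~\ref{lem:game}, give $M\times[1,2^n]$ the metric
\[ \g_M+\big(1+\chi(\tau-j)^2f_{t(j)}^2\big)\,d\tau^2\qquad\text{for }\tau\in[j,j+1]. \]
Do this for all $L$ on disjoint translates of these intervals, and use the product metric elsewhere. By Lemma~\ref{lem:warp}, $X=M\times\R$ is a six-dimensional Hadamard manifold of bounded curvature, and $M\times J$ is convex for every interval $J$. A final rescaling, which does not affect ratios, puts the curvature in $[-1,0]$.

\emph{The requests.} By Theorem~\ref{thm:GW}, choose smooth convex functions $\psi_t$ on $M$ with
\[ \big|\psi_t-\dist_{K_t}-\alpha\dist(p,\cdot)^2/\lambda\big|\le1. \]
We claim that $\langle\nabla\psi_t,\nabla f_s\rangle\ge0$ for $t<s$. It suffices to consider a point $y$ with $\dist_{Q_s}(y)\ge\alpha\lambda$. Let $y'=\Pi_{Q_s}y$. Since $\Pi_{Q_s}$ is $1$-Lipschitz and $p\in Q_s$,
\[ \dist_{K_t}(y')\le\dist_{K_t}(y)+\alpha^3\lambda/2,\qquad \dist(p,y)^2\ge\dist(p,y')^2+\alpha^2\lambda^2. \]
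Hence $\psi_t(y)-\psi_t(y')\ge\alpha^3\lambda/2-2>0$. By convexity, $\psi_t$ is increasing at the end $y$ of $[y',y]$, which proves the claim.

The player starts at $(p,1)$. At step $t$ the adversary keeps a random half $\{j,\dots,j'\}$ of the current interval of integers, and requests
\[ \Big\{y\in M:\max_{i\le t}\psi_i(y)\le5\alpha\lambda\Big\}\times\big[j-\tfrac14,\ j'+\tfrac14\big]. \]
Only functions $f_s$ with $s>t$ occur over this interval. By the claim and Lemma~\ref{lem:warp}, the request is convex. The requests are compact and nested. They contain $(q,j)$ in their interior, because $\psi_i(q)\le4\alpha\lambda+1$. The projection of the $t$-th request to $M$ lies within $6\alpha\lambda$ of $K_t$.

\emph{The costs.} The optimum can move along $\{p\}\times\R$ to the surviving integer and then go to $q$. So $\OPT\le2^n+2\lambda\le3\lambda$.

Let $\delta_t=\dist(Q_t,K_t)$, and consider a path between the two possible requests at step $t$. If its projection to $M$ comes within $\delta_t/2$ of $Q_t$, then its length is at least $2(\delta_t/2-6\alpha\lambda)$. Otherwise it crosses the slab between the two requests with $f_t\ge\delta_t/2-2\alpha\lambda$ throughout, and its length is at least $\pi(\delta_t/2-2\alpha\lambda)$. In both cases the length is at least $\delta_t-12\alpha\lambda$.

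The player's position before step $t$ is independent of the adversary's choice at that step. So every online algorithm has expected cost at least
\[ \frac12\sum_{t=1}^n(\delta_t-12\alpha\lambda)\ge(L/2-6)\,\lambda . \]
Since $\lambda\ge1$ and $L$ is arbitrary, no bound of the form $C\cdot\OPT+C'$ holds on $X$.
\end{proof}

\end{document}
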